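\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\f}{\varphi}
\newcommand{\ve}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Rectifiability below dimension three under the\\ Measure Contraction Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
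The Measure Contraction Property $\MCP(K,N)$ is a weak synthetic lower bound on the Ricci curvature. It follows from the Curvature-Dimension condition for any transport exponent, and it also holds on the unrectifiable Heisenberg group. We show that every $\MCP(K,N)$ space with $N<3$ is rectifiable and has a unique normed tangent cone almost everywhere. The same holds for any $N$ when the Assouad dimension is less than three. Nothing is assumed about branching of geodesics, Hilbertianity or collapsing.

In arbitrary dimension, we prove that a Cheeger chart of dimension $k$ is rectifiable when $k=1$ and when $k>N-1$. The proofs rest on a balance of fluxes for the gradient fields of distance functions.
\end{abstract}

\tableofcontents

\section{Introduction}

Lott--Villani \cite{LV} and Sturm \cite{St} used optimal transport to define the Curvature-Dimension condition $\CD(K,N)$ on a metric measure space $(X,\sfd,\mm)$. If one of the two transported measures is required to be a Dirac mass, one obtains the Measure Contraction Property $\MCP(K,N)$ of Ohta \cite{Oh} and Sturm \cite{St}. We use Ohta's version, which every $\CD(K,N)$ space satisfies \cite{Ra}.

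Akdemir, Cavalletti, Colinet, McCann and Santarcangelo \cite{ACCMS}, building on \cite{CMi}, proved that the conditions $\CD_p(K,N)$ attached to the costs $\sfd^p$, $p>1$, agree under essential non-branching assumptions. They compare these conditions through the gradient lines of distance functions. They also note that, with or without branching, each $\CD_p(K,N)$ implies $\MCP(K,N)$. We ask what this common consequence says about the local structure of the space, and distance functions will again be the tool.

The basic structural question is whether such spaces are rectifiable. We call a Borel set \emph{$k$-rectifiable} if, up to an $\mm$-null set, it is a countable union of Borel sets bi-Lipschitz to subsets of $\R^k$, on which $\mm\ll\mathcal H^k$. We call $X$ \emph{rectifiable} if it is a countable union of such sets, where $k$ may vary. Allowing $k$ to vary is necessary, by the branching examples of Ketterer--Rajala \cite{KR} and Magnabosco \cite{Ma}.

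Mondino and Naber \cite{MN} proved that $\RCD(K,N)$ spaces are rectifiable. Their proof uses the splitting theorem, which is unavailable outside the Hilbertian setting. For $\MCP(K,N)$ the answer is negative in general, because the Heisenberg group satisfies $\MCP(0,5)$ \cite{Ju}. The positive results closest to ours concern non-collapsed spaces. Magnabosco, Mondino and Rossi \cite{MMR} proved rectifiability of $\MCP(K,N)$ spaces with finite upper $N$-density and unique tangents, and S.~Li \cite{Li} recently removed the assumption on tangents. The density assumption says that the dimension of $\mm$ is exactly $N$. Our results need no such assumption.

\begin{theorem}[Rectifiability below dimension three]\label{T:1}
Let $(X,\sfd,\mm)$ satisfy $\MCP(K,N)$. Assume that $N<3$ or, more generally, that every bounded subset of $X$ has Assouad dimension less than $3$. Then $X$ is rectifiable. At $\mm$-a.e.\ point the tangent cone is unique, and is a normed space with a multiple of Lebesgue measure.
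\end{theorem}

In particular, an Ahlfors $Q$-regular $\MCP(K,N)$ space cannot have $Q\in(1,2)\cup(2,3)$, however large $N$ is.

Theorem \ref{T:1} comes from a statement valid in all dimensions. By \cite{Ch,EB}, an $\MCP(K,N)$ space is covered almost everywhere by Cheeger charts. The dimension of a chart is called the \emph{analytic dimension} of $X$ at its points. We write $\dim_A$ for Assouad dimension.

\begin{theorem}[Charts of dimension one or of codimension less than one]\label{T:2}
Let $(U,\f)$ be a $k$-dimensional Cheeger chart of an $\MCP(K,N)$ space. For $\mm$-a.e.\ $x\in U$ the following holds. If $(Y,\hat\f)$ is a blow-up of $(X,\f)$ at $x$ and
\[
k=1\qquad\text{or}\qquad \dim_AY<k+1,
\]
then $\hat\f$ is an isometry onto the normed space $T_xX$. In particular, $U$ is $k$-rectifiable whenever $k=1$ or $k>N-1$.
\end{theorem}

Doubling and a Poincar\'e inequality do not suffice for this. The unrectifiable spaces of Laakso \cite{La} and Kleiner--Schioppa \cite{KS} have both properties and analytic dimension one. By Theorem \ref{T:2}, no bi-Lipschitz change of distance, combined with passage to an equivalent measure, turns them into $\MCP$ spaces.

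The method also gives a criterion with no bound on the dimension. Following Cheeger--Kleiner \cite{CK}, a Lipschitz map $F$ is \emph{Lipschitz light} if there is $C$ with the following property: for each $r>0$, every finite chain with steps at most $r$ whose image under $F$ has diameter at most $r$ has diameter at most $Cr$.

\begin{theorem}[Lipschitz light maps force rectifiability]\label{T:3}
If an $\MCP(K,N)$ space admits a Lipschitz light map to some $\R^n$, then the conclusions of Theorem \ref{T:1} hold.
\end{theorem}

These results do not decide whether all $\CD(K,N)$ spaces are rectifiable. Nor do we know that the threshold $3$ is optimal. The Heisenberg group shows that Theorem \ref{T:1} fails for Assouad dimension $4$ and for $N=5$, and that $k=1$ cannot be replaced by $k=2$ in Theorem \ref{T:2}.

\subsection{Structure of the paper}

Section \ref{S:pre} collects the known results that we use. Section \ref{S:fields} constructs gradient fields of distance functions. Section \ref{S:fibres} proves a connectedness property of blow-ups, and Section \ref{S:one} treats analytic dimension one. The three theorems are deduced in Section \ref{S:main}.

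\subsection{Brief Overview}

By Cheeger--Kleiner--Schioppa \cite{CKS}, a chart blows up to a submetry $\f:Y\to E$ onto a normed space of dimension $k$. Rectifiability follows once the fibres of $\f$ are shown to be points. Further blow-ups of $Y$ may have analytic dimension larger than $k$. We exclude this separately in each theorem, so suppose it does not happen.

Then every Lipschitz function on $Y$ can be differentiated with respect to $\f$. If $v$ is an exposed point of the unit ball of $E$, with exposing functional $\xi$, the only possible gradient of $\xi\circ\f$ is the constant field $v$. Laplacian comparison for $\pm\xi\circ\f$ makes this field divergence free.

Suppose that $Y$ has two separate sheets over a half-space. Send a plane wave in direction $v$ along the first sheet. Its straight continuation uses all of the incoming flux, so none is left to reach the second sheet. Since the wave does reach it, we get a contradiction. It follows that non-trivial fibres contribute a full extra dimension.

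When $k=1$, gradients take only the values $\pm1$. A similar balance then determines all Busemann-type functions, and shows that geodesics cannot turn.

\section{Prerequisites}\label{S:pre}

\subsection{The Measure Contraction Property}

Throughout, $(X,\sfd)$ is a complete separable length space with more than one point, $\mm$ is a locally finite Borel measure of full support, and $1<N<\infty$. Since $\MCP(K,N)$ becomes weaker as $K$ decreases \cite{Oh}, we take $K\le0$. Put $a=\sqrt{-K/(N-1)}$ and
\[
\beta_t(r)=t\Big(\frac{\sinh(atr)}{\sinh(ar)}\Big)^{N-1},
\]
which is read as $t^N$ when $a=0$. Note that $\partial_t|_{t=1}\beta_t(r)\le N+(N-1)ar$.

\begin{definition}[$\MCP(K,N)$]
The space satisfies $\MCP(K,N)$ if for each $p\in X$ and each Borel set $A$ with $0<\mm(A)<\infty$ there is a measure $\Pi$ on constant speed geodesics $\gamma:[0,1]\to X$ with $\gamma_0=p$ such that, writing $\mathrm e_t(\gamma)=\gamma_t$,
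\[
(\mathrm e_1)_\sharp\Pi=\mm|_A,\qquad (\mathrm e_t)_\sharp\big(\beta_t(\sfd(p,\gamma_1))\,\Pi\big)\le\mm\quad\text{for }t\in[0,1].
\]
\end{definition}

We use the following facts from \cite{Oh}. Such spaces satisfy the Bishop--Gromov inequality. Hence they are proper, geodesic and locally doubling, and their bounded subsets have Assouad dimension at most $N$. The condition is stable under pointed measured Gromov--Hausdorff convergence.

Consequently, let $r_i\to0$ and $x_i\in X$, and let $c_i$ normalize the measure of $B(x_i,r_i)$. Then a subsequence of $(X,\sfd/r_i,c_i\mm,x_i)$ converges to an $\MCP(0,N)$ space $Y$, which we call a \emph{weak tangent}. Given a Lipschitz map $\f$ to a finite-dimensional vector space, we may assume that $(\f-\f(x_i))/r_i$ converges to a map $\hat\f$ on $Y$. The pair $(Y,\hat\f)$ is a weak tangent of $(X,\f)$. If $x_i=x$ for all $i$, it is a \emph{blow-up at $x$}, and $Y$ is a tangent cone.

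The Assouad dimension is the infimum of those $\alpha$ for which, for some $C$ and all $0<r<R$, balls of radius $R$ contain at most $C(R/r)^\alpha$ points that are $r$-separated. It bounds the Hausdorff dimension from above and does not increase under passage to weak tangents.

\subsection{Derivatives}

Write $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\sfd(x,y)$, and let $\Lip_c$ denote the compactly supported Lipschitz functions. A $k$-dimensional \emph{Cheeger chart} is a Borel set $U$ of positive measure together with a Lipschitz map $\f:X\to\R^k$, with the following property. For every Lipschitz $f$ and a.e.\ $x\in U$ there is a unique linear form $Df(x)$ such that
\begin{equation}\label{E:diff}
f(y)-f(x)=Df(x)\big(\f(y)-\f(x)\big)+o(\sfd(x,y)).
\end{equation}
For a.e.\ $x\in U$, the formula $\|\xi\|_{x,*}=\lip(\xi\circ\f)(x)$ defines a norm on linear forms. The space $\R^k$ with the dual norm is denoted by $T_xX$.

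A $1$-Lipschitz map $\f:Y\to E$ to a normed space is a \emph{submetry} if for all $y\in Y$ and $w\in E$ there is $y'$ with $\f(y')=\f(y)+w$ and $\sfd(y,y')=\|w\|$.

\begin{theorem}[Differentiable structure]\label{T:known}
Let $X$ satisfy $\MCP(K,N)$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.3]{EB} with \cite{Ch})} Up to a null set, $X$ is a countable disjoint union of Cheeger charts.
\item \textup{(\cite[Theorem 1.11]{CKS})} For each chart $(U,\f)$ and a.e.\ $x\in U$, every blow-up $\hat\f:Y\to T_xX$ at $x$ is a submetry.
\item \textup{(\cite{DMR})} For each $k$-dimensional chart, $\f_\sharp(\mm|_U)\ll\mathcal L^k$.
\end{enumerate}
\end{theorem}

The differential satisfies $\|Df\|_*=\lip f$ a.e., obeys the Leibniz and chain rules, and vanishes a.e.\ on each level set of $f$ \cite{Ch}.

A \emph{field} is a measurable choice of $b(x)\in T_xX$ with $\|b(x)\|\le1$. We write $b(f)=Df(b)$. In each chart the coordinates of a field are bounded by the Lipschitz constant of the chart. Hence any sequence of fields $b_n$ has a subsequence which \emph{converges weakly} to a field $b$, meaning that $b_n(f)\rightharpoonup b(f)$ weakly-$*$ in $L^\infty$ for every Lipschitz $f$.

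\subsection{Models}

\begin{definition}[Tight models]
A \emph{$k$-model} is an $\MCP(0,N)$ space $Y$ together with a submetry $\f$ onto a $k$-dimensional normed space $E$. It is \emph{tight} if all charts of $Y$ have dimension at most $k$. It is \emph{hereditarily tight} if it and all its weak tangents are tight.
\end{definition}

Weak tangents of a model are models with the same target. We abbreviate $\xi\circ\f$ to $\xi\f$.

In any model, $\lip(\xi\f)=\|\xi\|_*$ everywhere for each $\xi\in E^*$. Thus $\xi\mapsto D(\xi\f)(y)$ embeds $E^*$ isometrically in $T_y^*Y$ for a.e.\ $y$. In a tight model this embedding is onto. We then identify $T_yY$ with $E$, so that fields take values in the unit ball of $E$ and
\begin{equation}\label{E:ident}
b(\xi\f)=\xi(b)\quad\text{a.e.}
\end{equation}

\begin{lemma}[Failure of tightness]\label{L:nontight}
A $k$-model which is not tight has a weak tangent $(Y',\f')$ with $\f'=A\circ\psi$. Here $\psi$ is a submetry from $Y'$ onto a normed space of dimension at least $k+1$, and $A$ is linear.
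\end{lemma}

\begin{proof}
Take a chart of dimension at least $k+1$. Blow up at a point of this chart where $\f$ is differentiable and Theorem \ref{T:known}(2) applies.
\end{proof}

\section{Gradient fields of distance functions}\label{S:fields}

We say that a field $b$ satisfies $\operatorname{div}b\le\kappa$ on an open set $O$, where $\kappa\ge0$, if
\[
\int b(g)\,d\mm\ge-\kappa\int g\,d\mm\qquad\text{for all }0\le g\in\Lip_c(O).
\]
Let $0\le\chi\in\Lip_c(O)$, and let $w$ be Lipschitz with $|w|\le\ve$ on the support of $\chi$. Testing with $\chi(\ve\pm w)$ gives an elementary form of the div--curl lemma:
\begin{equation}\label{E:divcurl}
\Big|\int\chi\,b(w)\,d\mm\Big|\le2\ve\int(\lip\chi+\kappa\chi)\,d\mm .
\end{equation}

The next proposition is a version of the Laplacian comparison theorem; compare Gigli \cite{Gi} and Cavalletti--Mondino \cite{CMo}. We give a proof because we assume neither strict convexity nor non-branching. Contracting disjoint cells towards finitely many points is a familiar device, used for instance in \cite{CH}.

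\begin{proposition}[Laplacian comparison]\label{P:lap}
Let $X$ satisfy $\MCP(K,N)$. Let $S$ be closed and non-empty, put $\sfd_S=\sfd(\cdot,S)$, and let $O$ be a bounded open set on which $\sfd_S\ge\rho>0$. Then there is a field $b$ such that, on $O$,
\[
b(\sfd_S)=1\ \text{a.e.},\qquad \operatorname{div}b\le(N-1)(\rho^{-1}+a).
\]
\end{proposition}

\begin{proof}
First let $S=\{p_1,\dots,p_n\}$, and put $\sfd_j=\sfd(\cdot,p_j)$. Let $A_j$ be the set of points at which $j$ is the least index with $\sfd_j=\sfd_S$. Suppose $z$ lies on a geodesic from $p_j$ to $y\in A_j$. Then $j$ is minimizing at $z$, and every index minimizing at $z$ is minimizing at $y$. Hence $z\in A_j$.

For each $j$ with $\mm(A_j\cap O)>0$, let $\Pi_j$ be the measure given by $\MCP$ for $p_j$ and $A_j\cap O$. Disintegrate it over $y=\gamma_1$ into probability measures $\Pi^y$. For $y\in A_j\cap O$ put
\[
Q_tf(y)=\int\frac{f(y)-f(\gamma_t)}{(1-t)\,\sfd_j(y)}\,\Pi^y(d\gamma).
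\]
Choose $t_i\uparrow1$ so that, on each chart $(U,\f)$, the bounded maps $Q_{t_i}\f$ converge weakly-$*$ on $U\cap O$. Call the limit $b$, and set $b=0$ outside $O$.

For Lipschitz $f$, the functions $Q_tf$ are uniformly bounded, and \eqref{E:diff} gives $Q_tf-Df(Q_t\f)\to0$ a.e. Testing on subsets of charts where $Df$ is bounded, we get $Q_{t_i}f\rightharpoonup b(f)$. Since $\limsup_{t\to1}|Q_tf|\le\lip f$, we have $\|b\|\le1$. Moreover $b(\sfd_S)=b(\sfd_j)=1$ a.e.\ on $A_j\cap O$.

Let $0\le g\in\Lip_c(O)$ and put $f=g/\sfd_j$. The geodesics charged by $\Pi_j$ stay in $A_j$, so
\[
\int f(\gamma_t)\,\beta_t(\sfd_j(\gamma_1))\,d\Pi_j\le\int_{A_j}f\,d\mm=\int f(\gamma_1)\,d\Pi_j .
\]
Rearrange, divide by $1-t$ and let $t=t_i\to1$. This gives
\[
\int_{A_j}\sfd_j\,b(f)\,d\mm\ge-\int_{A_j}\big(N+(N-1)a\,\sfd_j\big)f\,d\mm .
\]
On $A_j$ we have $\sfd_j\,b(f)=b(g)-g/\sfd_j$. Summing over $j$ proves the proposition for finite $S$.

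For general $S$, choose finite sets $S_n\subset S$ with $\sfd_{S_n}\to\sfd_S$ uniformly on $O$. Let $b$ be a weak limit of the corresponding fields $b_n$. The divergence bound passes to the limit. Applying \eqref{E:divcurl} to $b_n$ with $w=\sfd_{S_n}-\sfd_S$ gives $b(\sfd_S)=1$ a.e.\ on $O$.
\end{proof}

\begin{definition}[Distance-like functions]
A $1$-Lipschitz function $u:Y\to\R$ is \emph{distance-like} if for all $y\in Y$ and $r>0$ there is $y'$ with $\sfd(y,y')=r$ and $u(y')=u(y)-r$.
\end{definition}

A unit vector $v\in E$ is \emph{exposed} by $\xi\in E^*$ if $\|\xi\|_*=1$ and $v$ is the only point of the unit ball where $\xi=1$. The exposed points form a symmetric set, and they span $E$ by Straszewicz's theorem.

\begin{corollary}[Sources at infinity]\label{C:inf}
Let $Y$ satisfy $\MCP(0,N)$.
\begin{enumerate}
\item For each distance-like $u$ there is a field $b$ with $b(u)=1$ a.e.\ and $\operatorname{div}b\le0$ on $Y$.
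\item If $(Y,\f)$ is a tight model and $v$ is exposed, the constant field $v$ satisfies $\int v(g)\,d\mm=0$ for all $g\in\Lip_c(Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
On $\{u>-L\}$ we have $u+L=\sfd(\cdot,\{u\le-L\})$. Fix $y_0$, apply Proposition \ref{P:lap} on $B(y_0,L/2)$, and take a weak limit as $L\to\infty$. This proves (1).

If $\xi$ exposes $v$, both $\xi\f$ and $-\xi\f$ are distance-like. By \eqref{E:ident}, the fields given by (1) must be $v$ and $-v$. This proves (2).
\end{proof}

\begin{corollary}[A Friedrichs inequality]\label{C:fried}
Let $Y$ satisfy $\MCP(0,N)$, let $q\in Y$ and let $0<r<T$. There is $C=C(N,r,T)$ such that every Lipschitz $g\ge0$ vanishing on $B(q,r)$ satisfies
\[
\int_{B(q,T)}g\,d\mm\le C\int_{B(q,T)}\lip g\,d\mm .
\]
\end{corollary}

\begin{proof}
Let $b$ be the field of Proposition \ref{P:lap} for $S=\{q\}$ on $\{r/2<\sfd_S<2T\}$, so that $\operatorname{div}b\le\kappa=2(N-1)/r$. The function $\omega(t)=(\exp((\kappa+1)(T-t))-1)_+$ satisfies $\omega'+\kappa\omega\le-1$ for $t<T$. Test the divergence bound with $g\,\omega(\sfd_S)$.
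\end{proof}

\section{Tight models: from half-spaces to fibres}\label{S:fibres}

We begin with an example that shows why tightness is needed.

\begin{example}[A saddle]
Let $Y=\R^2$ with the $\ell^1$ distance and Lebesgue measure. The map $\f(x_1,x_2)=|x_2|-|x_1|$ is a submetry onto $\R$, and $\{\f<0\}$ has two components. This $1$-model is not tight: at almost every point, many unit vectors increase $\f$ at unit rate.
\end{example}

\subsection{Half-spaces}

\begin{theorem}[One sheet over each half-space]\label{T:half}
If $(Y,\f)$ is a tight model and $H\subset E$ is an open half-space, then $\f^{-1}(H)$ is connected.
\end{theorem}

\begin{proof}
After translating $\f$, write $H=\{n<0\}$ with $n\in E^*$. Suppose that $\f^{-1}(H)$ is the disjoint union of non-empty open sets $G$ and $G'$.

Choose an exposed point $v$ with $n(v)>0$, and let $\xi$ expose it. On the unit ball, $n$ is positive near $v$, and $1-\xi$ has a positive lower bound away from $v$. So there are $\Lambda,\delta>0$ with
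\begin{equation}\label{E:cone}
n(w)+\Lambda\big(1-\xi(w)\big)\ge2\delta\qquad\text{whenever }\|w\|\le1 .
\end{equation}
Define
\[
u(y)=\inf_{z\in G}\big\{\xi\f(z)+\sfd(z,y)\big\},\qquad e=u-\xi\f,\qquad f=n\f+\Lambda e .
\]
Then $u$ is $1$-Lipschitz, $e\ge0$, and $e=0$ on $G$.

\smallskip
\emph{Step 1: $u$ is distance-like.}
For $z\in G$ and $s>0$, choose $z'$ with $\f(z')=\f(z)-sv$ and $\sfd(z,z')=s$. A unit speed geodesic from $z$ to $z'$ projects to a $1$-Lipschitz curve along which $\xi$ decreases at unit rate. That curve has velocity $-v$, so it stays in $H$. Hence $z'\in G$.

Replacing $z$ by $z'$ does not increase $\xi\f(z)+\sfd(z,y)$. So the infimum defining $u(y)$ is approached by points $z$ arbitrarily far from $y$. Given $r>0$, take the point at distance $r$ from $y$ on a geodesic to each such $z$. By properness these points subconverge to some $y'$ with $\sfd(y,y')=r$ and $u(y')=u(y)-r$.

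\smallskip
\emph{Step 2: $f\ge0$ outside $G$.}
Let $y\notin G$ and $z\in G$. A geodesic from $z$ to $y$ contains a point $x$ with $n\f(x)\ge0$, since otherwise it would stay in $G$. Put $w=\f(y)-\f(x)$, so that $\|w\|\le\sfd(x,y)$. By \eqref{E:cone},
\[
\Lambda\big(\xi\f(z)+\sfd(z,y)-\xi\f(y)\big)\ge\Lambda\big(\sfd(x,y)-\xi(w)\big)\ge-n(w)\ge-n\f(y).
\]
Taking the infimum over $z$ gives $f(y)\ge0$.

In particular $e>0$ on $G'$. Thus the open set $O=\{e>0\}$ is non-empty, and $f\ge0$ on $O$. Put $R=\{e=0\}$.

\smallskip
\emph{Step 3: the flux through $R$.}
Let $b$ be the field that Corollary \ref{C:inf}(1) gives for $u$. Since $De=0$ a.e.\ on $R$, we have $\xi(b)=b(u)=1$ there. Hence $b=v$ a.e.\ on $R$.

Next, $v(e)=v(u)-1\le0$ a.e. So the cut-off $\theta_\eta=(1-e/\eta)_+$ satisfies $v(\theta_\eta)\ge0$. For $0\le W\in\Lip_c(Y)$, Corollary \ref{C:inf}(2) yields
\[
\int\theta_\eta\,v(W)\,d\mm=-\int W\,v(\theta_\eta)\,d\mm\le0 .
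\]
Letting $\eta\downarrow0$ gives $\int_Rb(W)\,d\mm\le0$. As $\operatorname{div}b\le0$, it follows that
\begin{equation}\label{E:flux}
\int_Ob(W)\,d\mm\ge0\qquad\text{for all }0\le W\in\Lip_c(Y).
\end{equation}

\smallskip
\emph{Step 4: the flux through $O$.}
By \eqref{E:cone}, $b(f)=n(b)+\Lambda(1-\xi(b))\ge2\delta$ a.e. Fix $y_0\in O$ and $T>f(y_0)$, and put
\[
W=\big(T-f_+-\delta\,\sfd(y_0,\cdot)\big)_+\in\Lip_c(Y).
\]
On $O$ we have $f_+=f$. Hence $b(W)\le-\delta$ a.e.\ on the non-empty open set $O\cap\{W>0\}$. Also $b(W)=0$ a.e.\ on $\{W=0\}$. This contradicts \eqref{E:flux}.
\end{proof}

\subsection{Consequences}

Fix an auxiliary Euclidean structure on $E$. Since $Y$ is geodesic, the components of its open subsets are path connected.

\begin{corollary}[One sheet over each ball]\label{C:ball}
In a hereditarily tight model, the preimage of every open Euclidean ball is connected.
\end{corollary}

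\begin{proof}
Let $B_t$ denote concentric open Euclidean balls of radius $t$. Suppose that $y_1$ and $y_2$ lie in different components of $\f^{-1}(B_{t_0})$. Let $\tau$ be the supremum of those $t\ge t_0$ for which they lie in different components of $\f^{-1}(B_t)$. Because paths are compact, $\tau$ is finite and the supremum is attained.

For small $r>0$, join $y_1$ to $y_2$ by a chain in $\f^{-1}(B_{\tau+r})$ with steps at most $r$. Using the submetry, move each point of the chain by at most $Cr$ into $\f^{-1}(\bar B_{\tau-r})$, leaving $y_1$ and $y_2$ fixed. Here and below $C$ denotes constants independent of $r$. Two consecutive points $z_r,z_r'$ of the new chain lie in different components of $\f^{-1}(B_\tau)$, and $\sfd(z_r,z_r')\le Cr$. A geodesic between them must leave $\f^{-1}(B_\tau)$. So the Euclidean distances of $\f(z_r)$ and $\f(z_r')$ from $\partial B_\tau$ lie in $[r,Cr]$.

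Rescale by $1/r$ at $z_r$ and let $r\to0$ along a subsequence. We obtain a weak tangent $(Y',\f')$. The rescaled balls $B_\tau$ converge to an open half-space $H$, and the two points converge to points $z,z'\in(\f')^{-1}(H)$. By Theorem \ref{T:half}, these are joined by a path whose projection is a compact subset of $H$.

Approximate a fine chain on this path by points of the rescaled spaces, and join consecutive points by geodesics. For small $r$ this connects $z_r$ to $z_r'$ inside $\f^{-1}(B_\tau)$, a contradiction.
\end{proof}

\begin{corollary}[Non-trivial fibres add a dimension]\label{C:dim}
If $(Y,\f)$ is a hereditarily tight $k$-model and $\f$ is not injective, then $Y$ has Hausdorff dimension at least $k+1$.
\end{corollary}

\begin{proof}
We may assume $\f(y_1)=\f(y_2)=0$ and $\sfd(y_1,y_2)=4r>0$. Let $\|w\|<r$ and $s\in(r,3r)$. The fibre over $w$ contains a point within distance $r$ of $y_1$ and a point within distance $r$ of $y_2$. By Corollary \ref{C:ball}, the preimage of every Euclidean ball centred at $w$ therefore meets the compact set $\{\sfd(y_1,\cdot)=s\}$. Hence so does the fibre over $w$. Thus the image of the Lipschitz map $(\f,\sfd(y_1,\cdot))$ has non-empty interior in $E\times\R$.
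\end{proof}

\section{Analytic dimension one}\label{S:one}

\subsection{Distance-like functions on tight $1$-models}

Let $(Y,h)$ be a tight $1$-model, with $E=\R$. Differentials and fields are now scalar functions, with $Dh=1$, $|Dg|=\lip g$ and $b(g)=b\,Dg$. Corollary \ref{C:inf}(2) reads
\begin{equation}\label{E:zero}
\int Dg\,d\mm=0\qquad\text{for all }g\in\Lip_c(Y).
\end{equation}
If $u$ is $1$-Lipschitz and $b(u)=1$, then $b=Du\in\{\pm1\}$ a.e.

\begin{proposition}[Classification of distance-like functions]\label{P:class}
Every distance-like function on a tight $1$-model has the form $u=\min\{\alpha+h,\alpha'-h\}$ with $\alpha,\alpha'\in(-\infty,+\infty]$.
\end{proposition}

\begin{proof}
Put $P=\{Du=1\}$, $e=u-h$ and $\alpha=\sup e$. Corollary \ref{C:inf}(1) gives $Du=\pm1$ a.e.\ and, together with \eqref{E:zero},
\begin{equation}\label{E:P}
\int_PDg\,d\mm=\frac12\int(1+Du)\,Dg\,d\mm\ge0\qquad\text{for }0\le g\in\Lip_c(Y).
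\end{equation}
Fix $c<\alpha$. We show that $P\cap\{e<c\}$ is null. For $L>0$ let
\[
S_L=\{e\le c\}\cap\{h\le-L\},\qquad e_L=\sfd(\cdot,S_L)-L-h,\qquad R_L=\{e_L=0\},
\]
where $e_L=+\infty$ if $S_L$ is empty. Since $h\le-L$ and $u\le c-L$ on $S_L$, and both functions are $1$-Lipschitz,
\begin{equation}\label{E:eL}
e_L\ge0,\qquad e_L\ge e-c .
\end{equation}
Choose a ball $B(q,r)$ and $\eta_0>0$ such that $e\ge c+\eta_0$ on $B(q,r)$.

\smallskip
\emph{Step 1: almost all of $P\cap\{e<c\}\cap\{h>-L\}$ lies in $R_L$.}
Put
\[
\omega=\min\{e_L,1\}\,(c-e)_+,\qquad W=\big(T-h-\tfrac12\sfd(q,\cdot)\big)_+ .
\]
The function $\omega$ vanishes on $\{h=-L\}$. So the function $g$ equal to $\omega W$ on $\{h\ge-L\}$ and to $0$ elsewhere belongs to $\Lip_c(Y)$.

We have $D\min\{e_L,1\}\le0$ a.e., and $De=0$ a.e.\ on $P$. Hence $D\omega\le0$ a.e.\ on $P$. Also $DW\le-\frac12$ a.e.\ on $\{W>0\}$. Therefore \eqref{E:P} forces $\omega=0$ a.e.\ on $P\cap\{h>-L\}\cap\{W>0\}$. Now let $T\to\infty$.

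\smallskip
\emph{Step 2: $\mm(R_L\cap B(q,T))\to0$ as $L\to\infty$, for each $T>r$.}
Only those $L$ with $S_L\ne\emptyset$ matter. Fix $0\le\chi\in\Lip_c(B(q,2T))$ with $\chi=1$ on $B(q,T)$. For large $L$, Proposition \ref{P:lap} gives a field $\sigma=1+De_L\in\{\pm1\}$ on $B(q,2T)$ with $\operatorname{div}\sigma\le\kappa_L$, where $\kappa_L\to0$.

Let $\theta_\eta=(1-e_L/\eta)_+$. Then $D\theta_\eta=0$ where $\sigma=1$, and $D\theta_\eta\ge0$ where $\sigma=-1$. Thus $(1-\sigma)D\theta_\eta=2|D\theta_\eta|$. By \eqref{E:zero} and the divergence bound,
\[
\int(1-\sigma)\,D(\chi\theta_\eta)\,d\mm\le\kappa_L\int\chi\,d\mm .
\]
Expanding the derivative, we find
\[
2\int\chi\,|D\theta_\eta|\,d\mm\le\kappa_L\int\chi\,d\mm+\int(1-\sigma)\,\theta_\eta\,|D\chi|\,d\mm .
\]
The last integral tends to $0$ as $\eta\downarrow0$, because $\sigma=1$ a.e.\ on $R_L\cap B(q,2T)$.

For $\eta<\eta_0$, \eqref{E:eL} shows that $\theta_\eta$ vanishes on $B(q,r)$. It equals $1$ on $R_L$. Corollary \ref{C:fried} now gives $\mm(R_L\cap B(q,T))\le C\kappa_L$, with $C$ independent of $L$.

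\smallskip
The two steps show that $P\cap\{e<c\}$ is null for every $c<\alpha$. So $u=\alpha+h$ a.e.\ on $P$, and $P$ is null if $\alpha=+\infty$. Replacing $h$ by $-h$ gives $u=\alpha'-h$ a.e.\ outside $P$, where $\alpha'=\sup(u+h)$. Thus the inequality $u\le\min\{\alpha+h,\alpha'-h\}$ is an equality a.e., and hence everywhere by continuity.
\end{proof}

\begin{corollary}[Geodesics do not turn]\label{C:line}
If $(Y,h)$ is a hereditarily tight $1$-model, then $h$ is an isometry.
\end{corollary}

\begin{proof}
Let $\gamma:[0,\ell]\to Y$ be a unit speed geodesic, and let $I\subset(0,\ell)$ be a compact interval. Put $\Delta(t,r)=(h(\gamma_{t+r})-h(\gamma_t))/r$. We claim that $|\Delta(t,r)|\to1$ uniformly in $t\in I$ as $r\downarrow0$.

Otherwise $|\Delta(t_i,r_i)|\le1-\ve$ for some $\ve>0$, $t_i\in I$ and $r_i\to0$. Rescale by $1/r_i$ at $\gamma_{t_i}$. Along a subsequence we obtain a weak tangent $(Y',h')$ and a line $\gamma'$ in it, with $|h'(\gamma'_1)-h'(\gamma'_0)|\le1-\ve$. The functions $(\sfd(\gamma_0,\cdot)-t_i)/r_i$ subconverge to a distance-like function $u$ with $u(\gamma'_s)=s$ for all $s\in\R$. Since $u$ is unbounded above, one of the two constants in Proposition \ref{P:class} is infinite. So $u=\pm h'+\mathrm{const}$, a contradiction.

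By continuity, $\Delta$ has constant sign on $I\times(0,r_0)$ for small $r_0$. Hence $h\circ\gamma$ is affine with slope $\pm1$ on $I$, and therefore on $[0,\ell]$.
\end{proof}

\subsection{The analytic dimension does not increase}

\begin{proposition}[Limits of one-dimensional charts]\label{P:soft}
Let $U$ be a $1$-dimensional chart of an $\MCP(K,N)$ space $X$. Let $Y$ be the limit of $X_i=(X,\sfd/r_i,\mm_i,x_i)$, where $r_i\to0$ and $\mm_i=c_i\mm$. Assume that
\begin{equation}\label{E:dens}
\mm_i\big(B(x_i,Tr_i)\setminus U\big)\to0\qquad\text{for every }T>0 .
\end{equation}
Then $Y$ admits no submetry onto a normed space of finite dimension at least $2$.
\end{proposition}

\begin{proof}
Suppose that $\psi:Y\to F$ is such a submetry, normalized to vanish at the base point $y_0$. Realize the convergence in a common proper metric space $Z$, and extend $\psi$ to a Lipschitz map on $Z$. Fix $0\le\chi\in\Lip_c(Z)$ supported in $B(y_0,1)$ with $\int\chi\,d\mm_i\to1$.

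Let $\theta\in F^*$ have norm one. On $Y\cap B(y_0,3)$, the function $\theta\psi+10$ is the distance from the compact set $Y\cap\{\theta\psi\le-10\}\cap\bar B(y_0,16)$. Approximate this set in Hausdorff distance by compact sets $S_i\subset X_i$, and put $u^i_\theta=\sfd_Z(\cdot,S_i)-10$. Then $u^i_\theta-\theta\psi\to0$ uniformly on $X_i\cap B(y_0,2)$. On these sets, Proposition \ref{P:lap} gives fields $b^i_\theta$ with $b^i_\theta(u^i_\theta)=1$ and with divergence bounded above uniformly in $i$.

Work with finitely many such $\theta$, and pass to a subsequence along which the limits
\[
\ell_\theta=\lim_i\int\chi\,b^i_\theta(\psi)\,d\mm_i\in F
\]
exist. They are bounded in terms of the Lipschitz constant of $\psi$.

Over $U$ the tangent spaces of $X_i$ are lines, which we identify isometrically with $\R$. Then $b^i_\theta=Du^i_\theta=:\sigma^i_\theta\in\{\pm1\}$ a.e.\ on $U\cap B(y_0,2)$. By \eqref{E:divcurl} and \eqref{E:dens},
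\[
\eta(\ell_\theta)=\lim_i\int\chi\,b^i_\theta(u^i_\eta)\,d\mm_i=\lim_i\int_U\chi\,\sigma^i_\theta\sigma^i_\eta\,d\mm_i .
\]
In particular $\theta(\ell_\theta)=1$. Signs satisfy $|\sigma-\sigma'|=1-\sigma\sigma'$, so
\[
\rho(\theta,\eta):=\lim_i\int_U\chi\,|\sigma^i_\theta-\sigma^i_\eta|\,d\mm_i=1-\eta(\ell_\theta)=1-\theta(\ell_\eta).
\]
Thus $\rho$ satisfies the triangle inequality, and $\rho(\theta,-\theta)=2$.

Take a segment from $\zeta$ to $\zeta+\omega$ in $F^*\setminus\{0\}$. For $0\le j\le M$ put $\zeta_j=\zeta+j\omega/M$ and $\theta_j=\zeta_j/\|\zeta_j\|_*$. Then
\[
\big(\|\zeta_j\|_*+\|\zeta_{j+1}\|_*\big)\,\rho(\theta_j,\theta_{j+1})=\frac1M\,\omega\big(\ell_{\theta_{j+1}}-\ell_{\theta_j}\big).
\]
The right-hand side telescopes. Hence $\rho(\theta_0,\theta_M)\le C/M$, with $C$ independent of $M$ and of the subsequence.

As $\dim F\ge2$, two such segments join a unit covector $\theta$ to $-\theta$. Applying the estimate to both along a common subsequence gives $2\le C/M$ for every $M$, which is absurd.
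\end{proof}

\section{Main Theorems}\label{S:main}

Let $(U,\f)$ be a $k$-dimensional chart of an $\MCP(K,N)$ space. Then $k\ge1$, since distance functions have $\lip=1$. Discard a null set, so that every $x\in U$ is a density point of $U$ and satisfies Theorem \ref{T:known}(2). Every blow-up at such a point is a $k$-model.

The last ingredient is standard; compare the corresponding step in \cite{Li}.

\begin{lemma}[Injective blow-ups give rectifiability]\label{L:rect}
Suppose that, for a.e.\ $x\in U$, every blow-up $(Y,\hat\f)$ at $x$ is tight with $\hat\f$ injective. Then $U$ is $k$-rectifiable. At a.e.\ $x\in U$ the only tangent cone is $T_xX$ with a multiple of Lebesgue measure.
\end{lemma}

\begin{proof}
An injective submetry is an isometry. By Corollary \ref{C:inf}(2), the measure on $Y=T_xX$ is invariant under translations in all exposed directions. So it is a multiple of Lebesgue measure.

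At each such $x$ we have $\liminf_{y\to x}|\f(y)-\f(x)|/\sfd(x,y)>0$. Indeed, if the ratio tended to zero along $y_i\to x$, a blow-up at the scales $\sfd(x,y_i)$ would have two points at distance one in the same fibre. Hence the sets
\[
U_j=\{x\in U:\ |\f(y)-\f(x)|\ge\sfd(x,y)/j\ \text{ for all }y\in B(x,1/j)\},\qquad j\ge1,
\]
cover almost all of $U$. The map $\f$ is bi-Lipschitz on each subset of $U_j$ of diameter less than $1/j$. Theorem \ref{T:known}(3) then gives $\mm\ll\mathcal H^k$ on these subsets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Let $(Y,\hat\f)$ be a blow-up at $x\in U$. We show that it is hereditarily tight and that $\hat\f$ is injective.

Suppose first that $\dim_AY<k+1$. Then $Y$ and all its iterated weak tangents have Hausdorff dimension less than $k+1$. None of them admits a submetry onto a normed space of dimension at least $k+1$. By Lemma \ref{L:nontight}, the model is hereditarily tight. By Corollary \ref{C:dim}, $\hat\f$ is injective.

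Suppose next that $k=1$. Consider the class of pointed limits which arise as in Proposition \ref{P:soft} from sequences satisfying \eqref{E:dens}. It contains $Y$, because $x$ is a density point and $\mm$ is locally doubling. It is preserved by rescaling and by changing the base point. By a diagonal argument it is also closed under limits. So it contains all iterated weak tangents of $Y$. By Proposition \ref{P:soft} and Lemma \ref{L:nontight}, the model is hereditarily tight. By Corollary \ref{C:line}, $\hat\f$ is an isometry.

Every blow-up satisfies $\dim_AY\le N$. The last assertion of the theorem therefore follows from Lemma \ref{L:rect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
Every tangent cone $Y$ satisfies $\dim_AY<3$. So for each chart, either $k=1$ or $\dim_AY<k+1$. The preceding proof verifies the hypothesis of Lemma \ref{L:rect} in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
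Let $F:X\to\R^n$ be Lipschitz light. Let $(Y,\hat\f)$ be a blow-up at a point $x\in U$ where $F$ is differentiable. Lipschitz lightness is scale invariant and passes to limits. Hence $DF(x)\circ\hat\f$ is Lipschitz light. So is $\hat\f$, and so are all its iterated weak tangents.

Suppose that the model is not hereditarily tight. Lemma \ref{L:nontight} then gives a Lipschitz light map $A\circ\psi$, where $\psi$ is a submetry and $Aw=0$ for some unit vector $w$. Using the submetry, construct points $y_0,y_1,\dots$ with $\sfd(y_j,y_{j+1})=1$ and $\psi(y_j)=\psi(y_0)+jw$. This chain is unbounded and $A\circ\psi$ is constant on it, a contradiction.

Thus the model is hereditarily tight. By Corollary \ref{C:ball}, the preimage under $\hat\f$ of a Euclidean ball of radius $r$ is path connected. By lightness it has diameter at most $Cr$. Hence $\hat\f$ is injective, and Lemma \ref{L:rect} applies.
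\end{proof}

\end{document}
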